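\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\title[Harmonic maps into the space of K\"ahler potentials]{The Dirichlet Problem for harmonic maps into the space of K\"ahler potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\ddb}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\ul}{\underline}
\newcommand{\ov}{\overline}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

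\begin{abstract}
We solve the Dirichlet problem for harmonic maps from a compact Riemannian manifold with boundary into the space of K\"ahler potentials, and for the Wess--Zumino--Witten equation on a holomorphic fibration over a base of any dimension. The solutions are $C^{1,1}$ up to the boundary, which is optimal. The proof bounds the real Hessian by the square of the gradient, and then bounds the gradient by blowing up along a fibre.
\end{abstract}

\maketitle

\section{Introduction}

Many questions about canonical K\"ahler metrics are questions about one infinite-dimensional space of nonpositive curvature. We first recall this space and its harmonic map equation, and then turn to the complex version of that equation.

\smallskip
Let $(X,\omega)$ be a closed K\"ahler manifold of dimension $n\geq1$. The space
\[
\HH=\{v\in C^\infty(X,\mathbb R):\ \omega_v=\omega+\ddb v>0\}
\]
carries the Riemannian metric $\|\dot v\|^2=\int_X\dot v^2\,\omega_v^n$. Mabuchi \cite{Ma}, Semmes \cite{Se} and Donaldson \cite{D99} showed that it is formally a symmetric space of nonpositive sectional curvature. Let $B$ be a compact Riemannian manifold of dimension $m$ with boundary. A map $B\to\HH$ is a function $u$ on $B\times X$, and its energy is
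\[
\EE(u)=\frac12\int_B\int_X|d_Bu|^2\,\omega_u^n\,dV_B .
\]
Write $u_a$ for the derivatives of $u$ along an orthonormal frame of $B$. The map is harmonic if
\begin{equation}\label{harm}
(\Delta_Bu)\,\omega_u^n-n\sum_{a=1}^m\sqrt{-1}\,\p u_a\wedge\ov\p u_a\wedge\omega_u^{n-1}=0,
\end{equation}
where $\p$ and $\ov\p$ act on $X$. For finite-dimensional targets of nonpositive curvature, the Dirichlet problem for harmonic maps was solved by Hamilton \cite{Ha}.

\smallskip
When $B$ is an interval, \eqref{harm} is the geodesic equation, a homogeneous complex Monge--Amp\`ere equation. Chen \cite{Ch} found solutions with bounded Laplacian. After further work of B\l ocki \cite{Bl}, Chu--Tosatti--Weinkove \cite{CTW} proved that they are $C^{1,1}$. By Lempert--Vivas \cite{LV} and Darvas--Lempert \cite{DL}, they need not be $C^2$.

\smallskip
For the complex version, let $(B,\beta)$ be a Hermitian manifold of complex dimension $m$. Let $\pi:Y\to B$ be a proper holomorphic submersion with fibres of dimension $n$, and let $\chi$ be a real $(1,1)$-form on $Y$ which is positive on the fibres. The Wess--Zumino--Witten (WZW) equation is
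\begin{equation}\label{wzw}
(\chi+\ddb u)^{n+1}\wedge\pi^*\beta^{m-1}=0 .
\end{equation}
For $m=1$ it is again a Monge--Amp\`ere equation \cite{D99}. On the projectivization of a vector bundle it is a Finsler version of the Hermitian--Yang--Mills equation, whose Dirichlet problem was solved by Donaldson \cite{D92}; compare the interpolation theory of Coifman--Semmes \cite{CS}. Over a closed base, \eqref{wzw} is the geodesic-Einstein equation of Feng--Liu--Wan \cite{FLW}, and Finski \cite{Fi} identified the algebraic obstructions to solving it approximately.

\smallskip
Much less is known about the two Dirichlet problems when $m\geq2$. Rubinstein--Zelditch \cite{RZ} solved \eqref{harm} for torus-invariant data on toric manifolds, where the Legendre transform makes the equation linear. The closest results to ours are those of K.-R. Wu \cite{Wu1,Wu2}. For products over Euclidean domains, he constructed continuous weak solutions of \eqref{wzw} and \eqref{harm} as Perron envelopes, and approximated them by their finite-dimensional counterparts. To our knowledge, the analogue of the theorems of Chen and Chu--Tosatti--Weinkove has remained open for every $m\geq2$. The general results on degenerate equations in \cite{CM,Yu} do not apply, because the operators here are not symmetric functions of the eigenvalues of the complex Hessian.

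\smallskip
We prove this analogue, for arbitrary bases and fibrations. Our starting point is that \eqref{wzw} is a complex $(n+1)$-Hessian equation whose reference metric has collapsed to $\pi^*\beta$. For a nondegenerate reference metric and a positive right-hand side, Collins--Picard \cite{CP} solved the Dirichlet problem given a subsolution. Their idea is to prove the boundary second order estimate with the scale
\[
K=1+\sup|\nabla u|^2
\]
of the interior estimate of Hou--Ma--Wu \cite{HMW}. A blow-up and the Liouville theorem of Dinew--Ko\l odziej \cite{DK} then bound the gradient. For the Monge--Amp\`ere equation, this scheme goes back to \cite{Ch,Bo}.

\smallskip
We follow this scheme, and the collapse of the metric creates two obstacles. First, the equation has no unitary symmetry mixing the base with the fibres. To get an interior estimate of scale $K$, we give different weights to the two kinds of direction. Second, the Liouville theorem is false: every bounded subharmonic function of the base variables solves the limit equation. We therefore show that the full gradient is controlled by its vertical part, and blow up inside a single fibre.

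\smallskip
We identify real $(1,1)$-forms with Hermitian forms. A $C^{1,1}$ function $u$ is \emph{admissible} for \eqref{harm} if, almost everywhere,
\[
\Delta_Bu+\sum_a\big(2\operatorname{Re}\p u_a(v_a)+\omega_u(v_a,\ov v_a)\big)\geq0
\quad\text{for all }v_1,\dots,v_m\in T^{1,0}X .
\]
It is admissible for \eqref{wzw} if, almost everywhere, $\sum_a(\chi+\ddb u)(W_a,\ov W_a)\geq0$ whenever $W_1,\dots,W_m\in T^{1,0}Y$ project to a unitary frame. Admissibility implies semipositivity on the fibres, and it follows from the equation wherever the form is positive on the fibres. For $m=1$ it is the usual plurisubharmonicity condition. Our results are the following.

\begin{thm}\label{thm-harm}
Let $(X,\omega)$ be a closed K\"ahler manifold, and let $B$ be a compact connected Riemannian manifold with nonempty smooth boundary. For every smooth map $\varphi:\p B\to\HH$ there is a unique admissible $u\in C^{1,1}(B\times X)$ which solves \eqref{harm} almost everywhere and equals $\varphi$ on $\p B\times X$. Moreover,
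\[
\EE(u)=\inf\{\EE(v):\ v:B\to\HH\text{ smooth},\ v|_{\p B}=\varphi\}.
\]
\end{thm}

\begin{thm}\label{thm-wzw}
Let $B$ be a compact connected domain with nonempty smooth boundary in an $m$-dimensional Hermitian manifold $(B',\beta)$. Let $\pi$ be a proper holomorphic submersion onto $B'$ with fibres of dimension $n\geq1$, and put $Y=\pi^{-1}(B)$. Let $\chi$ be a smooth real $(1,1)$-form on $Y$, positive on the fibres, and let $\Omega$ be a smooth volume form. Suppose that $\varphi\in C^\infty(\p Y)$ and that $\chi+\ddb\varphi>0$ on each fibre over $\p B$. Then for every smooth $f\geq0$ there is a unique admissible $u\in C^{1,1}(Y)$ with
\[
(\chi+\ddb u)^{n+1}\wedge\pi^*\beta^{m-1}=f^{n+1}\Omega\ \ \text{a.e.},\qquad u|_{\p Y}=\varphi .
\]
If $f>0$, then $u\in C^\infty(Y)$ and $\chi+\ddb u$ is positive on the fibres.
\end{thm}

No curvature condition is imposed on $B$ or on the fibres, and no convexity condition on $\p B$. The form $\chi$ need not be closed. Replacing it by $\chi-\frac\lambda m\pi^*\beta$ therefore solves the geodesic-Einstein equation with any Einstein constant $\lambda$. For $f=0$ the solution is the Perron envelope (Remark \ref{rem-env}), so this envelope is $C^{1,1}$. The regularity is optimal for every $m$: a geodesic which is not $C^2$ can be pulled back to the product of an interval, or an annulus, with a closed manifold.

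\smallskip
In \S2 we put both equations in one form and deduce the theorems from an a priori estimate. In \S3 we differentiate the equation and compare the gradient with its vertical part. The interior second order estimate is proved in \S4, and the boundary estimates in \S5--6. The blow-up argument is in \S7.

\section{Setup}

\subsection{Notation}
We call the setting of Theorem \ref{thm-harm} case (H), and that of Theorem \ref{thm-wzw} case (W). In both there is a fibration $\pi:Y\to B$ and a complex subbundle $E\subset TY\otimes\mathbb C$ of rank $m+n$:
\begin{align*}
\text{(H)}&\qquad Y=B\times X,\quad E=(TB\otimes\mathbb C)\oplus T^{1,0}X,\quad\chi=\omega;\\
\text{(W)}&\qquad E=T^{1,0}Y .
\end{align*}
Let $V=E\cap\ker\pi_*$, and let $g_B$ be the Riemannian metric of $B$. In case (H), let $g$ be the product metric on $Y$. In case (W), let $g$ be a Hermitian metric for which $\pi$ is a Riemannian submersion. Tensors are extended complex-multilinearly, and $|Z|^2=g(Z,\ov Z)$.

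We fix torsion-free connections on $B$ and $Y$, both written $\nabla$, such that
\begin{equation}\label{conn}
E\text{ is parallel},\qquad\nabla\pi_*=0 .
\end{equation}
In case (H) we take the Levi-Civita connections. In case (W), we first glue the flat connections of holomorphic charts of $B$ by a partition of unity. In each holomorphic product chart of $Y$ we take the product of this connection with the flat one, and we glue again. The result satisfies \eqref{conn}, and $\nabla^2u$ restricts to the complex Hessian on $E\times\ov E$. These connections need not preserve the metrics.

By \eqref{conn}, $V$ is parallel and the fibres are totally geodesic. Also, $\pi_*$ commutes with parallel transport, with the curvature $\Rm$, and with covariant differentiation of projectable vector fields.

To a function $u$ we associate the Hermitian form $h[u]=\chi+\nabla^2u$ on $E$. The indices $a,b$ run from $1$ to $m$, the indices $i,j$ from $m+1$ to $m+n$, and $I$ over both ranges. A \emph{test frame} at a point is a basis $W=(W_I)$ of $E$ such that $(W_i)$ is a basis of $V$ and $(\pi_*W_a)$ is unitary. We write $Z_a$ for the $g$-horizontal part of $W_a$, and put
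\[
D(W)=\det\big(g(W_i,\ov W_j)\big)^{1/(n+1)},\qquad\F(W)=\sum_I|W_I|^2 .
\]
Then $\F\geq1$ and $D\leq\F^{n/(n+1)}$.

Let $h$ be a Hermitian form on $E$ whose restriction $h_V$ to $V$ is positive. Define
\[
S(h)=\min_W\sum_ah(W_a,\ov W_a),\qquad\sigma(h)=S(h)\det h_V,
\]
where the determinant is taken with respect to $g$. The minimum is attained when the $W_a$ are $h$-orthogonal to $V$, so $S$ is the trace of the Schur complement of $h_V$. The function $\sigma$ is a polynomial: in a $g$-unitary test frame it is the sum of the $m$ principal minors of order $n+1$ which contain $h_V$. In case (H), the left side of \eqref{harm} is $\sigma(h[u])\,\omega^n$. In case (W), the left side of \eqref{wzw} is $\sigma(h[u])$ times a fixed volume form.

Since $S$ is concave,
\[
\Gamma=\{h:\ h_V>0,\ S(h)>0\}
\]
is an open convex cone. Its closure consists of the forms with $\sum_ah(W_a,\ov W_a)\geq0$ for all test frames, because such a form lies in $\Gamma$ after adding $\delta g$ with $\delta>0$. In particular $\ov\Gamma$ contains the semipositive forms. As $S(h)\leq\sum_ah(Z_a,\ov Z_a)$, we have $\sigma=0$ on $\p\Gamma$.

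Put $F=\sigma^{1/(n+1)}$ on $\ov\Gamma$. After multiplying $f$ by a fixed positive function, both Dirichlet problems read
\begin{equation}\label{main}
h[u]\in\ov\Gamma,\qquad F(h[u])=f,\qquad u|_{\p Y}=\varphi .
\end{equation}
We allow any smooth $f\geq0$ in both cases. We will use the equation through the following variant of Gaveau's formula for the determinant \cite{Ga}.

\begin{lem}\label{lem-frame}
For $h\in\Gamma$ and every test frame $W$,
\begin{equation}\label{bellman}
\sum_Ih(W_I,\ov W_I)\geq(n+1)D(W)F(h).
\end{equation}
Equality holds if $h(W_a,\ov W_i)=0$ and $h(W_i,\ov W_j)=S(h)\delta_{ij}$, and then $S(h)=D(W)F(h)$.
\end{lem}

\begin{proof}
The left side is at least $S(h)$ plus the trace of the positive matrix $(h(W_i,\ov W_j))$. This matrix has determinant $D(W)^{n+1}\det h_V$. Apply the arithmetic-geometric mean inequality to $S(h)$ and its $n$ eigenvalues.
\end{proof}

A frame as in the equality case is called \emph{optimal}. The lemma shows that $F$ is a minimum of linear functions on $\Gamma$. Hence $F$ is concave, and by continuity
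\begin{equation}\label{super}
F(h+h')\geq F(h)+F(h'),\qquad h,h'\in\ov\Gamma .
\end{equation}
If $u$ is smooth, $h[u]\in\Gamma$ and $W$ is optimal for $h[u]$, the lemma also shows that
\[
Lv=\sum_I\nabla^2v(W_I,\ov W_I)
\]
is $(n+1)S/F$ times the linearization of $F$. Thus $L$ has smooth coefficients. It is elliptic, since the real and imaginary parts of vectors in $E$ span $TY$.

For a function $v$ on $B$, the sum $\sum_I\nabla^2v(W_I,\ov W_I)$ is the same for all test frames. It is the Laplacian $\Delta_Bv$, which in case (W) is the Chern Laplacian. Let $\rho$ solve
\[
\Delta_B\rho=1,\qquad\rho|_{\p B}=0 .
\]
Then $\rho<0$ in the interior, and $d\rho\neq0$ on $\p B$ by the Hopf lemma. We regard $\rho$ also as a function on $Y$. It provides a subsolution for any data.

\begin{lem}\label{lem-sub}
There are $c_0>0$ and $\ul u\in C^\infty(Y)$, equal to $\varphi$ on $\p Y$ and depending on $f$ only through an upper bound, such that for all test frames
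\begin{equation}\label{sub}
\sum_Ih[\ul u](W_I,\ov W_I)\geq c_0\F(W)+1+(n+1)(1+\sup f)D(W).
\end{equation}
Moreover $h[\ul u]\in\Gamma$ and $F(h[\ul u])\geq1+\sup f$.
\end{lem}

\begin{proof}
Extend $\varphi$ smoothly to $Y$. Then $h[\varphi]_V>0$ near $\p Y$. Since $\chi_V>0$, multiplying $\varphi$ by a cutoff function on $B$ makes this hold everywhere. Hence $h[\varphi](Z,\ov Z)\geq2c_0|Z|^2-C|\pi_*Z|^2$ for $Z\in E$. For $\ul u=\varphi+N_0\rho$, the left side of \eqref{sub} is at least $2c_0\F-Cm+N_0$. Since $D\leq\F^{n/(n+1)}$, this gives \eqref{sub} for large $N_0$. Letting $W_i\to0$ gives $S(h[\ul u])>0$. An optimal frame then gives the last assertion.
\end{proof}

\subsection{Continuity method}
Everything rests on the following estimate, which is proved in \S3--7.

\begin{thm}\label{thm-apriori}
Let $f>0$, and let $u\in C^\infty(Y)$ solve \eqref{main}. Then
\[
\sup_Y\big(|u|+|\nabla u|+|\nabla^2u|\big)\leq C,
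\]
where $C$ depends on the background geometry, on $\chi$ and $\varphi$, and on an upper bound for $\|f\|_{C^2}$. It does not depend on $\inf f$.
\end{thm}

Assume this theorem, and let $f>0$. Consider \eqref{main} with right-hand side $(1-t)F(h[\ul u])+tf$, for $t\in[0,1]$. At $t=0$ it is solved by $\ul u$. The set of $t$ with a smooth solution is open, since $L$ is invertible under Dirichlet conditions.

Along the path, $h[u]$ is bounded and $F(h[u])$ is bounded away from zero. So $h[u]$ stays in a compact subset of $\Gamma$, where the equation is concave and uniformly elliptic. The Evans--Krylov estimate and its boundary version (see \cite{CKNS} and \cite[Chapter 17]{GT}) bound $u$ in $C^{2,\gamma}(Y)$ for some $\gamma>0$. Schauder theory bounds all higher derivatives. The set of $t$ is therefore closed, and \eqref{main} has a smooth solution with $h[u]\in\Gamma$.

\subsection{The degenerate limit}
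Now let $f\geq0$. For $0<\epsilon\leq1$, let $u_\epsilon$ be a smooth solution with right-hand side $f+\epsilon$. By Theorem \ref{thm-apriori}, a sequence $u_\epsilon$ with $\epsilon\to0$ converges in $C^1$ to some $u\in C^{1,1}(Y)$, and the Hessians converge weakly. By convexity of $\ov\Gamma$ and concavity of $F$, we have $h[u]\in\ov\Gamma$ and $F(h[u])\geq f$ almost everywhere.

Suppose the last inequality is strict at an interior point $p$ where $u$ is twice differentiable. Then $h[u](p)\in\Gamma$. So there is a smooth $v$, touching $u$ strictly from below at $p$, with $h[v]\in\Gamma$ and $F(h[v])>f$ near $p$. The function $u_\epsilon-v$ has local minima at points tending to $p$. At these points $f+\epsilon\geq F(h[v])$ by \eqref{super}, which is false for small $\epsilon$. Thus $u$ solves \eqref{main} almost everywhere.

For uniqueness, let $u,u'$ be two $C^{1,1}$ solutions and let $0<s<1$. Choose $\delta>0$ with $h[\ul u]-\delta g\in\Gamma$ and $F(h[\ul u]-\delta g)>f$. Suppose that $(1-s)u'+s\ul u-u$ has a positive maximum, which must be interior. By Jensen's lemma \cite[Lemma A.3]{CIL}, its Hessian is at most $s\delta g$ on a set of positive measure. Almost everywhere on this set, \eqref{super} gives
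\[
f=F(h[u])\geq(1-s)F(h[u'])+sF(h[\ul u]-\delta g)>f,
\]
a contradiction. Letting $s\to0$ gives $u'\leq u$, and by symmetry $u'=u$. This proves Theorem \ref{thm-wzw} and the first assertion of Theorem \ref{thm-harm}.

\begin{rem}\label{rem-env}
Take case (W) with $f=0$. Consider the upper semicontinuous $v$ with $v\leq\varphi$ on $\p Y$ such that $\Delta_B(v\circ\iota)+\operatorname{tr}_\beta\iota^*\chi\geq0$, in the viscosity sense, for all local holomorphic sections $\iota$. This is the class of functions which are subharmonic on graphs, as in \cite{Wu1}. It contains $u$, the uniform limit of the $u_\epsilon$.

In fact $u$ is its largest element. Let $v$ be in the class, and put $w=u_\epsilon+s(u_\epsilon-\ul u)$ with $s>0$. At a positive maximum of $v-w$, testing on sections gives $h[w]\in\ov\Gamma$. Since $(1+s)h[u_\epsilon]=h[w]+sh[\ul u]$, \eqref{super} gives $(1+s)\epsilon\geq s$. Hence $v\leq w$ for small $\epsilon$. Let $\epsilon\to0$ and then $s\to0$.
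\end{rem}

\subsection{The energy}
We finish the proof of Theorem \ref{thm-harm} with a convexity computation of Calabi--Chen \cite{CC}. Here $f=0$, so $S(h[u_\epsilon])\,\omega_{u_\epsilon}^n=\epsilon^{n+1}\omega^n$. Let $v:B\to\HH$ be smooth with boundary value $\varphi$, and let $\delta>0$. Over each point of $B$, join $u_\epsilon$ to $v$ by the smooth path $v_t$, $0\leq t\leq1$, with
\[
\big(\ddot v_t-|\p\dot v_t|^2_{\omega_{v_t}}\big)\,\omega_{v_t}^n=\delta\,\omega^n .
\]
This is case (H) over an interval. The path depends smoothly on the point of $B$, by uniqueness and the implicit function theorem.

Let $s$ parametrize a curve in $B$, put $J=\p_sv_t$, and let $\mathrm D$ be the Levi-Civita connection of $\HH$. Then $\mathrm D_t\dot v_t=\delta\omega^n/\omega_{v_t}^n$ and $\mathrm D_sJ=\p_sJ-|\p J|^2_{\omega_{v_t}}$. Nonpositive curvature gives
\begin{align*}
\tfrac12\p_t^2\|J\|^2\geq\langle\mathrm D_s\mathrm D_t\dot v_t,J\rangle
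&=\p_s\langle\mathrm D_t\dot v_t,J\rangle-\langle\mathrm D_t\dot v_t,\mathrm D_sJ\rangle\\
&=\delta\int_X|\p J|^2_{\omega_{v_t}}\omega^n\geq0 .
\end{align*}
So $\EE(v_t)$ is convex in $t$. As $\ddot v_t>0$, we have $\dot v_0\leq v-u_\epsilon$. Over $\p B$, comparison with $\varphi+C\delta t(t-1)$ gives $-C\delta\leq\dot v_0\leq0$. The first variation formula now yields
\[
\EE(v)-\EE(u_\epsilon)\geq\frac d{dt}\Big|_{t=0}\EE(v_t)\geq-\epsilon^{n+1}\int_B\int_X(v-u_\epsilon)\,\omega^n\,dV_B-C\delta .
\]
Let $\delta\to0$ and then $\epsilon\to0$. We have $d_Bu_\epsilon\to d_Bu$ uniformly, and $\omega_{u_\epsilon}^n\to\omega_u^n$ weakly on each fibre \cite{BT}. Hence $\EE(u_\epsilon)\to\EE(u)$ and $\EE(v)\geq\EE(u)$. The $u_\epsilon$ are themselves competitors, so $\EE(u)$ is the infimum.

\section{Preliminary Estimates}

From now on $u$ is as in Theorem \ref{thm-apriori}. We replace $\chi$ by the Hermitian form $h[\ul u]$ and $u$ by $u-\ul u$, so that $u=0$ on $\p Y$. The letters $C,c$ denote positive constants with the dependence stated in that theorem. We write
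\[
H=\nabla^2u,\qquad K=1+\sup_Y|\nabla u|^2,\qquad K_v=1+\sup_Y|\nabla^vu|^2,
\]
where $\nabla^v$ is the gradient along the fibres.

At each point, $W$ is an optimal frame for $h=h[u]$, and $\F=\F(W)$. We denote the real and imaginary parts of the $W_I$ collectively by $U_\alpha$. Thus $Lv=\sum_\alpha\nabla^2v(U_\alpha,U_\alpha)$, and
\[
\sum_\alpha|U_\alpha|^2=\F,\qquad\sum_\alpha|\pi_*U_\alpha|^2=m .
\]
We also put
\[
\N=\sum_I|W_Iu|^2,\qquad P=\sum_I|H(W_I,\cdot)|^2,\qquad P_h=\sum_a|H(W_a,\cdot)|^2 .
\]
Finally, $P_v$ is defined like $P$, with the covectors $H(W_I,\cdot)$ restricted to the fibre.

\subsection{Barriers}

\begin{lem}\label{lem-c0}
We have $Lu\leq-c_0\F$ and $|\rho|\leq u\leq C|\rho|$. In particular $0\leq u\leq\mu$ for a uniform constant $\mu$, and $|\nabla u|\leq C$ on $\p Y$.
\end{lem}

\begin{proof}
Subtracting \eqref{sub} from the equality case of \eqref{bellman} gives $Lu\leq-c_0\F-1$. So $L(u+\rho)\leq0$, and $u\geq-\rho$. Let $\Delta_0v=\operatorname{tr}_g(\nabla^2v|_{E\times\ov E})$, a fixed elliptic operator. Applying \eqref{bellman} to a $g$-unitary test frame gives
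\begin{equation}\label{lap}
\Delta_0u\geq-C .
\end{equation}
Since $\Delta_0\rho=1$, the maximum principle gives $u\leq-C\rho$.
\end{proof}

\subsection{Differentiating the equation}
Let $p$ be an interior point, let $\xi\in T_pY$ be a unit vector, and put $\theta=|\pi_*\xi|$. Let $\gamma$ be the geodesic with $\gamma'(0)=\xi$, and identify the tangent spaces along $\gamma$ by parallel transport.

The Gram matrix $\mathsf G(t)$ of the transported vectors $\pi_*W_a$ is determined by the geodesic $\pi\circ\gamma$. So $\mathsf C(t)=\mathsf G(t)^{-1/2}$ satisfies
\begin{equation}\label{gram}
\mathsf C(0)=\mathrm{Id},\qquad|\mathsf C'(0)|\leq C\theta,\qquad|\mathsf C''(0)|\leq C\theta^2 .
\end{equation}
Given $\zeta\in V_p$, define
\begin{equation}\label{moving}
W_a(t)=\sum_b\mathsf C_{ab}(t)W_b+t(W_au)\zeta,\qquad W_i(t)=W_i+t(W_iu)\zeta,
\end{equation}
where the numbers $W_Iu$ are evaluated at $p$. For small $t$ this is a test frame at $\gamma(t)$. The endomorphism $\mathrm{Id}+t\,\zeta\otimes du$ of $V_p$ has determinant $1+t\,\zeta u$. Therefore
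\begin{equation}\label{Dt}
D(W(t))=D(W)\,|1+t\,\zeta u|^{2/(n+1)}\,k(t).
\end{equation}
The factor $k$ accounts for the variation of $g|_V$ along $\gamma$; it satisfies $k(0)=1$ and $|k'(0)|+|k''(0)|\leq C$. By Lemma \ref{lem-frame},
\begin{equation}\label{Phi}
\Phi(t)=\sum_Ih_{\gamma(t)}\big(W_I(t),\ov{W_I(t)}\big)-(n+1)D(W(t))f(\gamma(t))
\end{equation}
is nonnegative and vanishes at $0$. We use $\Phi'(0)=0$ here, and $\Phi''(0)\geq0$ in \S4.

Let $s_{a\bar b}=h(W_a,\ov W_b)$. Since $W_a$ is $h$-orthogonal to $V$,
\begin{equation}\label{schur}
s_{a\bar b}=H(W_a,\ov Z_b)+O(\F),\qquad\sum_as_{a\bar a}=D(W)f=O(\F).
\end{equation}

\begin{lem}\label{lem-T}
Let $T$ be a fixed smooth projectable vector field. Then
\begin{equation}\label{LT}
|L(Tu)|\leq C\big(\sqrt{\F P_v}+\sqrt{K_v}\,\F\big)+C\big(\sqrt{P_h}+|\nabla u|\big).
\end{equation}
If $T$ is vertical, the second bracket can be omitted.
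\end{lem}

\begin{proof}
Take $\zeta=0$ in \eqref{moving}. Then $\Phi'(0)=0$ reads
\[
\sum_\alpha(\nabla_\xi H)(U_\alpha,U_\alpha)=-2\operatorname{Re}\sum_{a,b}\mathsf C'_{ab}(0)s_{b\bar a}+O(\F)=O\big(\theta\sqrt{P_h}+\F\big).
\]
Commuting one pair of derivatives gives
\begin{align*}
L(Tu)={}&\sum_\alpha(\nabla_TH)(U_\alpha,U_\alpha)+2\sum_\alpha H(U_\alpha,\nabla_{U_\alpha}T)\\
&+\sum_\alpha du\big(\nabla^2_{U_\alpha,U_\alpha}T-\Rm(U_\alpha,T)U_\alpha\big).
\end{align*}
The first sum has just been estimated. In the other two, we split vectors into vertical and horizontal parts and use \eqref{conn}. For $\nabla_{U_\alpha}T$ these parts are $O(|U_\alpha|)$ and $O(|\pi_*U_\alpha|)$. For the argument of $du$ they are $O(|U_\alpha|^2)$ and $O(|\pi_*U_\alpha|^2)$. Only the $U_\alpha$ coming from the $W_a$ have nonzero projection, so \eqref{LT} follows. If $T$ is vertical, all the horizontal parts vanish.
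\end{proof}

\subsection{The horizontal gradient}
Fix a finite family of projectable vector fields spanning $TY$, and let $G$ be the sum of $(Tu)^2$ over this family. Define $G_v$ in the same way from vertical fields spanning $\ker\pi_*$. These functions are comparable to $|\nabla u|^2$ and $|\nabla^vu|^2$.

We have $U_\alpha(Tu)=H(U_\alpha,T)+du(\nabla_{U_\alpha}T)$, and so
\begin{equation}\label{square}
L\big((Tu)^2\big)\geq\sum_\alpha H(U_\alpha,T)^2-2|Tu|\,|L(Tu)|-CK_v\F-C|\nabla u|^2 .
\end{equation}
The last term is absent if $T$ is vertical. Summing over each family, and using Lemma \ref{lem-T} and Young's inequality, we obtain
\begin{align}
LG_v&\geq cP_v-CK_v\F,\label{LGv}\\
LG&\geq cP-C\sqrt{K\F P_v}-C\sqrt{KK_v}\,\F-C|\nabla u|^2 .\label{LG1}
\end{align}
Since $P_v\leq P$, the second inequality implies
\begin{equation}\label{LG}
LG\geq cP-CK\F .
\end{equation}

\begin{prop}\label{prop-hor}
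$K\leq CK_v$.
\end{prop}

\begin{proof}
Let $\kappa=\sqrt{K/K_v}$, so that $K/\kappa=\kappa K_v=\sqrt{KK_v}$. By \eqref{LGv}, \eqref{LG1} and Young's inequality,
\[
L(G+\kappa G_v)\geq-C\sqrt{KK_v}\,\F-C|\nabla u|^2 .
\]
The vector $W_a-Z_a$ is vertical, of length at most $\sqrt\F$. Hence
\[
|\nabla u|^2\leq K_v+2\sum_a|Z_au|^2\leq C(\N+K_v\F).
\]
By Lemma \ref{lem-c0}, $L((\mu-u)^2)\geq2\N$ and $-Lu\geq c_0\F$. So for large uniform $C_1,C_2$, the function
\[
G+\kappa G_v+C_1(\mu-u)^2-C_2\sqrt{KK_v}\,u
\]
is a subsolution of $L$. On $\p Y$ it is at most $C$, since there $G\leq C$ and $G_v=0$. It follows that $K\leq C\sqrt{KK_v}$.
\end{proof}

\section{Interior Second Order Estimate}

In this section we reduce the Hessian bound to the boundary.

\begin{prop}\label{prop-int}
$\displaystyle\sup_Y|H|\leq C\Big(K+\sup_{\p Y}|H|\Big)$.
\end{prop}

As in \cite{Bl,CTW}, we maximize the real Hessian over directions. We then move the maximizing direction in step with the frame \eqref{moving}, so that all third order terms cancel. This is in the spirit of Krylov's quasiderivatives \cite{Kr}. A weight like the function $\psi$ below is used in \cite{STW}.

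\subsection{The test tensor}
Let $A,N\geq1$ be constants to be chosen, and define
\[
\psi(s)=-e^{A(\mu-s)},\qquad q(s)=2-e^{-s},\qquad\Theta=e^{\psi(u)} .
\]
On $[0,\mu]$ we have
\[
\psi'\geq A,\qquad\psi''=-A\psi',\qquad1\leq q\leq2,\qquad c\leq q'=-q''\leq1 .
\]
These functions are always evaluated at $u$. Until $A$ and $N$ are fixed, $C$ and $c$ are independent of both, while $C_A$ may depend on $A$. For example, $C_A^{-1}\leq\Theta\leq1$. Put
\[
Q=\Theta g+Nq\,\pi^*g_B,
\]
and let $M$ be the least constant such that
\[
R=MQ-Gg-H\geq0\quad\text{on }Y .
\]
There are a point $p$ and a unit vector $\xi\in T_pY$ with $R(\xi,\xi)=0$. If $p\in\p Y$, then $M\leq C_A(K+\sup_{\p Y}|H|)$. We now suppose that $p$ is interior and $M\geq K$, and prove that $M\leq C_AK$ for suitable $A$ and $N$.

Put $\theta=|\pi_*\xi|$. As $\xi$ is a null vector of $R$,
\begin{equation}\label{null}
H(\xi,\cdot)=(M\Theta-G)\,g(\xi,\cdot)+MNq\,\pi^*g_B(\xi,\cdot).
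\end{equation}
In \eqref{moving}, let $\zeta$ be $-\psi'$ times the $(1,0)$-part of the vertical component of $\xi$. Then
\begin{equation}\label{zeta}
g(\xi,\zeta)=-\tfrac12\psi'(1-\theta^2),\qquad|\zeta|^2=\tfrac12\psi'^2(1-\theta^2).
\end{equation}
Let $U_\alpha(t)$ be the real and imaginary parts of the $W_I(t)$, and put $\eta_\alpha=U_\alpha'(0)$. By \eqref{gram}, $W_I'(0)=(W_Iu)\zeta+O(\sqrt\F)$. Together with \eqref{zeta}, this gives
\begin{align}
\sum_\alpha|\eta_\alpha|^2&=\tfrac12\psi'^2(1-\theta^2)\N+O\big(\F+\psi'\sqrt{\F\N}\big),\label{eta1}\\
\sum_\alpha(U_\alpha u)\,g(\xi,\eta_\alpha)&=-\tfrac12\psi'(1-\theta^2)\N+O\big(\sqrt{\F\N}\big).\label{eta2}
\end{align}
We also have
\begin{equation}\label{eta3}
\sum_\alpha|\eta_\alpha|^2\leq C_A(\F+\N),\qquad|\pi_*\eta_\alpha|\leq C\theta,\qquad|U_\alpha''(0)|\leq C\sqrt\F .
\end{equation}

For a symmetric $2$-tensor $\tau$, define at $p$
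\[
\LL(\tau)=\sum_\alpha\Big[(\nabla^2_{U_\alpha,U_\alpha}\tau)(\xi,\xi)+4(\nabla_{U_\alpha}\tau)(\xi,\eta_\alpha)+2\tau(\eta_\alpha,\eta_\alpha)\Big].
\]
Each summand is the second derivative of $\tau(\xi+t\eta_\alpha,\xi+t\eta_\alpha)$ along the geodesic with velocity $U_\alpha$, with $\xi$ and $\eta_\alpha$ parallel. Hence $\LL(R)\geq0$, that is,
\begin{equation}\label{max}
\LL(H)+\LL(Gg)\leq M\LL(\Theta g)+MN\LL(q\,\pi^*g_B).
\end{equation}
For a function $v$ there is the product rule
\begin{equation}\label{product}
\LL(v\tau)=(Lv)\,\tau(\xi,\xi)+v\LL(\tau)+\sum_\alpha(U_\alpha v)\big[2(\nabla_{U_\alpha}\tau)(\xi,\xi)+4\tau(\xi,\eta_\alpha)\big].
\end{equation}
We estimate the four terms of \eqref{max} in turn.

\subsection{The Hessian term}

\begin{lem}\label{lem-H}
$\LL(H)\geq-CM(\Theta\F+N\theta^2)-C\sqrt{\F P}-C_AK(\F+\N)$.
\end{lem}

\begin{proof}
We expand the inequality $\Phi''(0)\geq0$, writing $h=\chi+H$ in \eqref{Phi}. By \eqref{eta3}, the contribution of $\chi$ is at most $C_A(\F+\N)$ in absolute value. We have $|\zeta u|\leq C_A\sqrt K$ and $D(W)\leq\F$. So by \eqref{Dt}, the contribution of $Df$ is at most $C_AK\F$ in absolute value. The contribution of $H$ is
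\[
\sum_\alpha\Big[(\nabla^2_{\xi,\xi}H)(U_\alpha,U_\alpha)+4(\nabla_\xi H)(U_\alpha,\eta_\alpha)+2H(\eta_\alpha,\eta_\alpha)+2H(U_\alpha,U_\alpha''(0))\Big].
\]
The last terms sum to $O(\sqrt{\F P})$. Therefore the first three sum to at least $-C\sqrt{\F P}-C_AK(\F+\N)$.

These three terms differ from $\LL(H)$ only by commutators. For a torsion-free connection and real vectors $U,\eta$, the Ricci identities give
\begin{align*}
(\nabla_\xi H)(U,\eta)&=(\nabla_UH)(\xi,\eta)+O\big(\sqrt K|U||\eta|\big),\\
(\nabla^2_{\xi,\xi}H)(U,U)&=(\nabla^2_{U,U}H)(\xi,\xi)-2H\big(U,\Rm(\xi,U)\xi\big)\\
&\qquad-2H\big(\xi,\Rm(\xi,U)U\big)+O\big(\sqrt K|U|^2\big).
\end{align*}
After summation over $\alpha$, the $O$ terms are bounded by $C_AK(\F+\N)$, and the first curvature term by $C\sqrt{\F P}$. The vector $Z=\sum_\alpha\Rm(\xi,U_\alpha)U_\alpha$ satisfies $|Z|\leq C\F$, and $|\pi_*Z|\leq C\theta$ by \eqref{conn}. So \eqref{null} gives
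\[
|H(\xi,Z)|\leq C(M\Theta+K)\F+CMN\theta^2 .
\]
The lemma follows.
\end{proof}

\subsection{The gradient term}
We have
\[
\sum_\alpha(U_\alpha G)^2\leq CK(P+K\F),\qquad|\LL(g)|\leq C_A(\F+\N).
\]
By \eqref{LG}, \eqref{eta3} and \eqref{product},
\[
\LL(Gg)\geq cP-C_A\sqrt{K(P+K\F)(\F+\N)}-C_AK(\F+\N).
\]
Adding Lemma \ref{lem-H} and using Young's inequality, we get
\begin{equation}\label{left}
\LL(H)+\LL(Gg)\geq cP-CM(\Theta\F+N\theta^2)-C_AK(\F+\N).
\end{equation}

\subsection{The weights}
Apply \eqref{product} to $\Theta g$ and divide by $\Theta$. By \eqref{eta1} and \eqref{eta2}, the three resulting terms are
\[
\psi'Lu+(\psi''+\psi'^2)\N,\qquad\psi'^2(1-\theta^2)\N,\qquad-2\psi'^2(1-\theta^2)\N,
\]
up to errors $O(\F+\psi'\sqrt{\F\N})$. The terms in $\psi'^2$ cancel when $\xi$ is vertical, which is the reason for our choice of $\zeta$. In general,
\begin{equation}\label{w1}
\LL(\Theta g)\leq\Theta\Big[-c_0\psi'\F-A\psi'\N+C\F+C\psi'\sqrt{\F\N}\Big]+C_A\theta^2\N .
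\end{equation}
The second weight absorbs the last term. By \eqref{conn}, the covariant derivatives of $\pi^*g_B$ are pulled back from $B$. Since $|\pi_*U_\alpha|\leq1$ and $|\pi_*\eta_\alpha|\leq C\theta$, \eqref{product} gives
\begin{equation}\label{w2}
\LL(q\,\pi^*g_B)\leq\theta^2\big(q'Lu+q''\N+C+C\sqrt\N\big)\leq\theta^2(C-c\N).
\end{equation}

\subsection{Choice of constants}
Substitute \eqref{left}, \eqref{w1} and \eqref{w2} in \eqref{max}, and divide by $M$:
\begin{align*}
\frac{cP}M\leq{}&\Theta\Big[-c_0\psi'\F-A\psi'\N+C\F+C\psi'\sqrt{\F\N}\Big]\\
&+(C_A-cN)\theta^2\N+CN\theta^2+\frac{C_AK}M(\F+\N).
\end{align*}
We have $C\psi'\sqrt{\F\N}\leq\frac12c_0\psi'\F+C'\psi'\N$ and $\psi'\geq A$. So we can fix $A$ such that the bracket is at most $-2(\F+\N)$. We then require $cN\geq C_A$.

Suppose that $M/K$ exceeds a large constant depending on $A$. Then the last term is at most $\Theta(\F+\N)$, and also $G\leq M\Theta$. We are left with
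\begin{equation}\label{final}
\frac{cP}M+\Theta\F\leq CN\theta^2 .
\end{equation}
In particular $\theta>0$. Evaluate \eqref{null} on the $W_a$, and note that
\[
\sum_a|g_B(\pi_*\xi,\pi_*W_a)|^2\geq\theta^2/2 .
\]
Using \eqref{final}, $\Theta\leq1$ and $M\geq1$, we find
\[
\tfrac12M^2N^2\theta^2\leq2P+2M^2\Theta^2\F\leq CM^2N\theta^2 .
\]
This is impossible once $N$ is fixed large enough. Hence $M\leq C_AK$.

With $A$ and $N$ fixed, we have shown that $H\leq C(K+\sup_{\p Y}|H|)\,g$, whether $p$ is interior or not. The matching lower bound follows from \eqref{lap}, as $\Delta_0$ is uniformly elliptic. This proves Proposition \ref{prop-int}. \qed

\section{Boundary Mixed Normal-Tangential Estimates}

Let $\nu$ be the inner unit normal of $\p Y$. If $T,T'$ are fixed vector fields tangent to $\p Y$, then $T(T'u)=0$ there. So by Lemma \ref{lem-c0},
\begin{equation}\label{tangential}
|H(T,T')|=|du(\nabla_TT')|\leq C\quad\text{on }\p Y .
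\end{equation}
For the mixed derivatives we need the exact power $K^{1/2}$, because they will be squared in \S6.

\begin{prop}\label{prop-mixed}
For every unit vector $T$ tangent to $\p Y$, we have $|H(\nu,T)|\leq CK^{1/2}$.
\end{prop}

\subsection{Tangential derivatives}
Fix $\delta>0$ such that $d\rho\neq0$ on the collar $Y_\delta=\{|\rho|\leq\delta\}$. On $Y_\delta$, define $P_t$ like $P$, with the covectors $H(W_I,\cdot)$ restricted to $\ker d\rho$. Clearly $P_v\leq P_t$. The equation lets us control the normal components that occur in Lemma \ref{lem-T} as well.

\begin{lem}\label{lem-Ph}
On $Y_\delta$ we have $\sqrt{P_h}\leq C(\sqrt{P_t}+\F)$.
\end{lem}

\begin{proof}
After a unitary change of the $W_a$, we may assume
\begin{equation}\label{adapted}
Z_a\rho=0\quad(a<m),\qquad|Z_m\rho|\geq c .
\end{equation}
By \eqref{schur}, $|s_{a\bar b}|\leq C(\sqrt{P_t}+\F)$ when $b<m$. The matrix $(s_{a\bar b})$ is Hermitian with trace $O(\F)$, so all its entries obey this bound. By \eqref{schur} again, so does $H(W_a,\ov Z_m)$. Finally, every unit vector is a bounded multiple of $\ov Z_m$ plus a bounded vector in $\ker d\rho\otimes\mathbb C$.
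\end{proof}

Fix a finite family of projectable vector fields on $Y_\delta$ which lie in $\ker d\rho$ and span it. Let $G_t$ be the sum of $(Tu)^2$ over this family. For $T$ in the family, Lemmas \ref{lem-T} and \ref{lem-Ph} give
\begin{equation}\label{LTt}
|L(Tu)|\leq C\big(\sqrt{\F P_t}+K^{1/2}\F\big).
\end{equation}
Then \eqref{square} gives
\begin{equation}\label{LGt}
LG_t\geq cP_t-CK\F .
\end{equation}

\subsection{The barrier}
The difference between the solution and the subsolution, which is now $u$ itself, serves as a barrier as in Guan \cite{Gu}. Following \cite{CP}, we give it the weight $K^{1/2}$, and give the quadratic term the weight $K^{-1/2}$. For $T$ in our family, put
\[
\Psi_\pm=N_1K^{1/2}u-K^{-1/2}G_t\pm Tu .
\]
By Lemma \ref{lem-c0}, \eqref{LTt} and \eqref{LGt},
\begin{align*}
L\Psi_\pm&\leq(C-c_0N_1)K^{1/2}\F-cK^{-1/2}P_t+C\sqrt{\F P_t}\\
&\leq(C'-c_0N_1)K^{1/2}\F .
\end{align*}
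On $\p Y$ we have $\Psi_\pm=0$. On $\{|\rho|=\delta\}$ we have $u\geq\delta$, so that $\Psi_\pm\geq(N_1\delta-C)K^{1/2}$. For a large uniform $N_1$, the maximum principle gives $\Psi_\pm\geq0$ on $Y_\delta$. Therefore
\[
|Tu|\leq N_1K^{1/2}u\leq CK^{1/2}|\rho| .
\]
It follows that $|\nu(Tu)|\leq CK^{1/2}$ on $\p Y$. Since $H(\nu,T)=\nu(Tu)-du(\nabla_\nu T)$ and the family spans $T\p Y$, Proposition \ref{prop-mixed} is proved. \qed

\section{Boundary Double Normal Estimate}

In \cite{CP}, the hardest step is a lower bound for the tangential part of the operator, and that bound depends on the infimum of the right-hand side. Here the boundary is a union of fibres, and the lower bound is supplied by the boundary data. This is why the shape of $\p B$ plays no role.

\begin{prop}\label{prop-normal}
On $\p Y$ we have $|H(\nu,\nu)|\leq CK$.
\end{prop}

\begin{proof}
The function $u$ vanishes on each fibre over $\p B$. So on $\p Y$ we have $h_V=\chi_V\geq cg$, and hence $0<S(h)=f^{n+1}/\det h_V\leq C$. Choose the frame as in \eqref{adapted}, and let $(e_i)$ be an $h$-unitary basis of $V$. By the definition of $S$,
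\begin{equation}\label{bdry-id}
\sum_ah(Z_a,\ov Z_a)=S(h)+\sum_{a,i}|h(Z_a,\ov e_i)|^2 .
\end{equation}
The $e_i$ are bounded and tangent to $\p Y$. By \eqref{tangential} and Proposition \ref{prop-mixed}, the right side of \eqref{bdry-id} lies between $0$ and $CK$.

The vectors $Z_a$ with $a<m$ are tangential, and $Z_m$ is $\kappa\nu$ plus a tangential vector, where $|\kappa|\geq c$. So the left side of \eqref{bdry-id} equals $|\kappa|^2H(\nu,\nu)+O(K^{1/2})$.
\end{proof}

Thus $|H|\leq CK$ on $\p Y$. Together with Propositions \ref{prop-int} and \ref{prop-hor}, this gives
\begin{equation}\label{scale}
\sup_Y|\nabla^2u|+\sup_Y|\nabla u|^2\leq CK_v .
\end{equation}

\section{Blow-up argument}

It remains to bound the right side of \eqref{scale}.

\begin{prop}\label{prop-grad}
$K_v\leq C$.
\end{prop}

\begin{proof}
Suppose not. Then there are solutions $u_\ell$, with the same background and boundary data and with right-hand sides bounded in $C^2$, and points $p_\ell\in Y$ such that
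\[
M_\ell=|\nabla^vu_\ell|(p_\ell)=\sup_Y|\nabla^vu_\ell|\longrightarrow\infty .
\]
We may assume $p_\ell\to p_\infty$. Take a product chart $(y,z)$ at $p_\infty$, where $y$ is a coordinate on $B$ and $z$ is holomorphic on the fibres. Write $p_\ell=(y_\ell,z_\ell)$, and put
\[
v_\ell(z)=u_\ell(y_\ell,z_\ell+z/M_\ell).
\]
The fibres have no boundary. So these functions are defined on balls which exhaust $\mathbb C^n$, even if $p_\infty\in\p Y$.

By Lemma \ref{lem-c0} and \eqref{scale},
\[
0\leq v_\ell\leq\mu,\qquad\|v_\ell\|_{C^2}\leq C,\qquad|dv_\ell(0)|\geq c .
\]
Since $h[u_\ell]_V>0$, the complex Hessian of $v_\ell$ is bounded below by $-CM_\ell^{-2}$. A subsequence therefore converges in $C^1_{\rm loc}$ to a bounded plurisubharmonic function $v$ on $\mathbb C^n$ with $dv(0)\neq0$. But a bounded subharmonic function on a complex line is constant, so $v$ is constant. This is a contradiction.
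\end{proof}

Lemma \ref{lem-c0}, \eqref{scale} and Proposition \ref{prop-grad} give Theorem \ref{thm-apriori}. By \S2, the proofs of Theorems \ref{thm-harm} and \ref{thm-wzw} are complete.

\end{document}
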